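\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{mainthm}{Theorem}\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\T}{\mathbb T}\newcommand{\E}{\mathbb E}
\newcommand{\bS}{\mathbb S}\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}\newcommand{\cX}{\mathcal X}\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}\newcommand{\cD}{\mathcal D}
\newcommand{\Diffp}{\mathrm{Diff}_\partial}\newcommand{\su}{\mathfrak{su}}
\newcommand{\cok}{\operatorname{cok}J}\newcommand{\ind}{\operatorname{ind}}
\newcommand{\wt}{\widetilde}

\title{Exotic spheres and diffeomorphisms of the 4-ball}
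\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every homotopy sphere in the image of the Gromoll map of the 4-ball bounds a parallelisable manifold. In particular, no exotic sphere of even dimension comes from a family of diffeomorphisms of the 4-ball. The proof uses, for each prime $p$, the moduli space of framed $SU(p)$-instantons of charge one.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Diffp(D^4)$ be the group of diffeomorphisms of the 4-ball that fix a neighbourhood of the boundary. Three lines of work have supplied elements of its homotopy groups.

Firstly, Watanabe~\cite{Wat} used surgery on trivalent graphs to construct classes of infinite order in many positive degrees.

Secondly, in degree zero there are Watanabe's theta class, the barbell diffeomorphisms of Budney and Gabai~\cite{BG}, and the twin twists of Gay~\cite{Gay}. Kosanovi\'c~\cite{Kos} expressed these through graspers and parameterised surgery, and showed that those with an unknotted sphere give at most one nontrivial class. Gabai, Gay and Hartman~\cite{GGH} have announced that this class is indeed nontrivial.

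Finally, Kang, Park and Taniguchi~\cite{KPT} proved $\pi_0\Diffp(D^4)\neq0$ by Seiberg--Witten theory, with an example that lies outside the image of this parameterised surgery.

The surgery constructions all come with pseudo-isotopies to the identity; see \cite[Prop.~4.4]{Kos} and \cite{BW}. One would like to know whether this is a limitation of the constructions or a property of dimension four. The classical way to measure this is the \emph{Gromoll map}~\cite{Gro}
\begin{equation}\label{eq:gromoll}
\Gamma\colon\pi_k\Diffp(D^d)\longrightarrow\pi_0\Diffp(D^{k+d})\cong\Theta_{k+d+1},\qquad k+d\geq5.
\end{equation}
It regards a family of diffeomorphisms as one diffeomorphism of $D^k\times D^d$, and uses that to glue a homotopy sphere. The map is zero for $d\leq3$, by Hatcher~\cite{Hat}. For $d=6$, Crowley, Schick and Steimle~\cite{CSS} showed that in infinitely many degrees its image contains spheres which do not even bound spin manifolds. For $d=4$, Weiss~\cite{Wei} showed that the image misses the Milnor spheres. We know of no published result that confines the image to the subgroup $bP$ of spheres bounding parallelisable manifolds.

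\subsection{The Gromoll map of the 4-ball}
Our main result is the following.

\begin{mainthm}\label{thm:main}
For every $k\geq1$, each homotopy sphere in the image of
\[
\Gamma\colon\pi_k\Diffp(D^4)\longrightarrow\Theta_{k+5}
\]
bounds a parallelisable manifold.
\end{mainthm}

Equivalently, the normal invariant $\eta(\Sigma)\in\pi_{k+5}(G/O)$ of such a sphere $\Sigma$ vanishes, so the 4-ball sees nothing of the cokernel of the $J$-homomorphism. It is clear that $\eta(\Sigma)$ lifts to $G(4)/O(4)$, but that is much weaker. For example, $\mu\in\pi_9^s$ and $\alpha_1\beta_1\in\pi_{13}^s$ both desuspend to $S^3$~\cite{Toda}, and both are normal invariants of exotic spheres.

The starting point is Donaldson's idea~\cite{Don} that instantons of charge one give a nullbordism of a 4-manifold. Used in families, as in Ruberman's work~\cite{Rub}, they give a nullbordism of the total space of an $S^4$-bundle. This says little about $\eta(\Sigma)$ unless the nullbordism is close to being framed. We arrange this one prime $p$ at a time, by taking the gauge group to be $SU(p)$ and dividing by a regular circle in it. The proof has four steps.
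\begin{itemize}
\item (Section~\ref{sec:families}) We introduce a classifying space $\cB$ for the relevant bundles. It carries a map $\nu$ to $(G/O)_{(p)}$ and a stable cohomotopy class $g$ of degree $4p-6$.
\item (Proposition~\ref{prop:J}) The index bundle of the instanton equation over $\cB$ is $p$-locally fibre homotopy trivial. This is the key point.
\item (Lemma~\ref{lem:bubble}) On the bundles that underlie concentrated instantons, $\nu$ computes $\eta(\Sigma)$.
\item (Proposition~\ref{prop:W}) Cutting the moduli space down by $g$ gives a nullbordism whose boundary covers the total space with degree prime to $p$.
\end{itemize}
From gauge theory we need only Uhlenbeck's theorems, the index theorem, and the instantons on the round sphere. No gluing theorem is used.

\subsection{Consequences}
Recall from \cite{KM} that $bP_m$ is zero for $m$ odd, and has order at most two for $m\equiv2\pmod4$.

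\begin{maincor}\label{cor:even}
If $k$ is odd, then every element of $\pi_k\Diffp(D^4)$, regarded as a diffeomorphism of $D^k\times D^4$, is isotopic to the identity relative to the boundary. Consequently, the total space of any smooth $S^4$-bundle over $S^{k+1}$ is diffeomorphic to that of a linear one. If $k$ is a positive multiple of $4$, the only exotic sphere that can come from $\pi_k\Diffp(D^4)$ is the Kervaire sphere.
\end{maincor}

\begin{maincor}\label{cor:PL}
The map $\pi_*(PL_4/O_4)\to\pi_*(G/O)$ is zero. Hence the stable spherical fibration of every piecewise linear $\R^4$-bundle over a sphere is that of a vector bundle.
\end{maincor}

Theorem~\ref{thm:main} and both corollaries fail with $6$ in place of $4$, by \cite{CSS}. This paper does not decide which elements of $bP_{k+6}$, if any, lie in the image of $\Gamma$. It also says nothing about the nontriviality of the theta class.

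\subsection*{Conventions}
We fix a prime $p$ and write $v_p$ for the $p$-adic valuation. Stable homotopy $\pi_*^s$ and stable cohomotopy $\pi^*$ are unreduced and $p$-local. A virtual vector bundle is \emph{$J$-trivial} if its stable spherical fibration is trivial after localising at $p$. Realification is denoted by $r$.

We write $\T=U(1)$, and $Y_{h\T}$ for the Borel construction of a $\T$-space $Y$. The standard representation of $\T$, and the line bundles it induces, are denoted by $t$. We put $u=c_1(t)$ and
\[
[q]=1+t+\dots+t^{q-1},\qquad V=1\oplus t\oplus\dots\oplus t^{p-1}.
\]
The one-point compactification of $\R\oplus t^{\oplus j}$ is $S^{1+jt}$. The group $\T$ acts on $U(V)$ by conjugation. The Bott classes of $S^2$ and $S^4$ are $\beta_2$ and $\beta=\beta_2\times\beta_2$. An \emph{instanton} is an anti-self-dual connection, and its \emph{charge} is $c_2$.

\section{Framed families of bundles}\label{sec:families}

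In Section~\ref{subsec:E} we fix the $S^4$-bundle to be studied. In Sections~\ref{subsec:B} and~\ref{subsec:classes} we describe the space $\cB$ and the classes $\nu$ and $g$.

\subsection{The sphere bundle}\label{subsec:E}
Since $\Theta_6=0$, we may assume $k\geq2$. Fix $\varphi\in\pi_k\Diffp(D^4)$, and put $n=k+5$ and $\Sigma=\Gamma(\varphi)\in\Theta_n$.

Write $S^4=D_0\cup D_\infty$ as the union of two hemispheres, with equator $S^3\ni *$ and with $\infty$ the centre of $D_\infty$. Represent $\varphi$ by diffeomorphisms of $S^4$ supported in the interior of a smaller ball $D'\subset\operatorname{int}D_0$. Clutching gives a smooth $S^4$-bundle
\[
E\longrightarrow B=S^{k+1}.
\]
Choose a ball $B'\subset B$. Let $\Delta\subset E$ be the subbundle over $B'$ with fibre $D'$, and let $E'=E\setminus\operatorname{int}\Delta$. The bundle is smoothly trivialised near $E'$. The Alexander trick extends this trivialisation to a fibrewise homeomorphism $h\colon E\to B\times S^4$. It exhibits $\Delta$ as the smoothing of $B'\times D'$, relative to the boundary, that corresponds to $\Sigma$. Let $\kappa\colon E\to E/E'\cong S^n$ be the collapse.

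Choose metrics on the fibres $E_b$ that are round near $E'$. As $E$ is 2-connected, its vertical tangent bundle $T^vE$ has spinor bundles $S^\pm$.

\subsection{The classifying space}\label{subsec:B}

\begin{defn}
Let $Y$ be a $\T$-space with an invariant map to $B$. A \emph{framed family} over $Y$ is an equivariant Hermitian bundle $\E$ of rank $p$ on $Y\times_BE$, of charge one on each fibre, with an equivariant isometry $\E|_{Y\times\{\infty\}}\cong Y\times V$.
\end{defn}

Extend the framing over $D_\infty$, and then from $*$ over the other half of each fibre. The two trivialisations differ on the equator by a based clutching function $S^3\to U(V)$. Thus a framed family determines a homotopy class of maps
\[
Y_{h\T}\longrightarrow\cB:=\bigl(\Omega^3_1U(V)\bigr)_{h\T},
\]
where $\Omega_1^3$ denotes the component of charge one. Define $L\in K^0(\cB)$ by writing the class of the universal bundle on $\cB\times S^4$ as $V+\beta L$.

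Serre~\cite{Ser} showed that $SU(p)$ is $p$-locally a product of spheres. We need an equivariant version.

\begin{lem}\label{lem:split}
There are based $\T$-maps $\iota_j\colon S^{1+jt}\to SU(V)$, for $1\leq j\leq p-1$, with the following properties.
\begin{enumerate}
\item The map $\iota_1$ is a homeomorphism onto $SU(1\oplus t)$.
\item The product $\iota_1\cdots\iota_{p-1}\colon\prod_jS^{1+jt}\to SU(V)$ is a $p$-local equivalence of the underlying spaces.
\item The bundle clutched by $\iota_j$ has class $V+\beta_2U_j$, where $U_j\in\wt K_\T(S^{jt})$ is a Thom class with $\psi^qU_j=[q]^jU_j$ for all $q\geq1$.
\end{enumerate}
\end{lem}

\begin{proof}
Regard $V$ as the polynomials of degree less than $p$, and identify $S^t$ with $\PP(1\oplus t)$, based at the constants. Multiplication of linear polynomials gives a $\T$-map $(S^t)^j\to\PP(V)$. For $z\in S^1$ and a line $\ell\subset V$, let $R(z,\ell)\in U(V)$ act by $z$ on $\ell$ and trivially on $\ell^\perp$. Composing, we get a $\T$-map $f\colon S^1\times(S^t)^j\to U(V)$.

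For $i=1,\dots,j$ in turn, replace $f$ by $f\cdot f_i^{-1}$, where $f_i$ is $f$ with its $i$-th variable in $S^t$ set to the basepoint. The result has determinant one, and is trivial as soon as one variable is at the basepoint. It therefore defines $\iota_j$. The map $\iota_1$ is the usual homeomorphism $\Sigma\C P^1\cong SU(2)$.

Let $\gamma$ be the tautological line bundle of $\PP(V)$. It pulls back to the product $\gamma_1\cdots\gamma_j$ of the tautological bundles on $(S^t)^j$. The map $R$ clutches $V+\beta_2\gamma$, and clutching is additive under pointwise products. So (3) holds with $U_j=\prod_i(\gamma_i-1)$, because $(\gamma_i-1)(\gamma_i-t)=0$.

Similarly, $R$ pulls the primitive generator $e_j\in H^{2j+1}(U(V))$ back to the suspension of $\pm c_1(\gamma)^j$. Hence $\iota_j^*e_j$ is $j!$ times a generator. Since $j<p$, this gives (2).
\end{proof}

We orient $S^3$ so that maps of degree one to $S^{1+t}$ have charge one. Put
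\[
\cX=\bigl(\Omega_1^3S^{1+t}\bigr)_{h\T},\qquad
\cB'=\Bigl(\Omega_1^3S^{1+t}\times\prod_{j\geq2}\Omega^3S^{1+jt}\Bigr)_{h\T}.
\]
Then $\cX$ is a retract of $\cB'$. By the lemma, $\cB'\to\cB$ is an isomorphism on $\Z_{(p)}$-homology, and hence on every $p$-local cohomology theory. So a class on $\cX$ in such a theory determines a class on $\cB$ that restricts to it.

\subsection{Two classes}\label{subsec:classes}
Over $\cX$, evaluation is a fibrewise homotopy equivalence
\begin{equation}\label{eq:ev}
\cX\times S^3\longrightarrow S^{1+t}=SU(1\oplus t).
\end{equation}
The target is the unit sphere bundle of $\R\oplus\su(1\oplus t)$. A vector bundle with a fibre homotopy trivialisation is classified by a map to $G/O$, which is an infinite loop space. We obtain
\[
\nu\colon\cB\longrightarrow(G/O)_{(p)}.
\]

\begin{prop}\label{prop:g}
There is a class $g\in\pi^{4p-6}(\cB)$ whose image in rational cohomology is $\pm u^{2p-3}/p$.
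\end{prop}

\begin{proof}
It suffices to work over $\cX$. There \eqref{eq:ev} trivialises the stable spherical fibration of $t$. The zero section $S^0\to S^t$ therefore gives a class $\hat u\in\pi^2(\cX)$ with image $\pm u$.

The James construction $JS^t$ is related to $\Omega S^{1+t}$ by $\T$-maps that are weak equivalences, and the James--Hopf maps $\Sigma JS^t\to\Sigma(S^t)^{\wedge i}$ are equivariant~\cite{Jam}. Over $\cX$ we thus have a fibrewise based map $e\colon S^2\to JS^t$. Composing its suspension with the $p$-th James--Hopf map gives a fibrewise map $S^3\to S^{1+pt}$. This is a class $\hat\xi\in\pi^{2p-2}(\cX)$. Let $\xi$ be its rational image.

Let $\omega_i\in H^{2i}_\T(JS^t;\Q)$ be the pullback of the Thom class under the $i$-th James--Hopf map. The fixed set of $JS^t$ is $JS^0=\{0,1,2,\dots\}$, and $\omega_i$ restricts to $\binom ai u^i$ at the point $a$. The finite stages of $JS^t$ have only even cohomology, so restriction to the fixed set is injective. Hence
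\[
p!\,\omega_p=\omega_1(\omega_1-u)\cdots(\omega_1-(p-1)u).
\]
Now $e^*\omega_1$ is a generator $\sigma$ of $H^2(S^2)$, and $e^*\omega_p=\pm\sigma\xi$. Since $\sigma^2=0$, we get $p\,\xi=\pm u^{p-1}$. Take $g=\hat u^{p-2}\hat\xi$.
\end{proof}

\section{The spherical fibration of the index}\label{sec:J}

We will see in Lemma~\ref{lem:index} that the index bundle of the framed instanton equation is $\pm2r(L\bar V)$. This section proves the following.

\begin{prop}\label{prop:J}
The virtual bundle $r(L\bar V)$ over $\cB$ is $J$-trivial.
\end{prop}

It suffices to prove this over $\cB'$. This space has finite type, and $BG$ has finite homotopy groups. So it even suffices to prove it over each finite connected complex $Y$ mapping to $\cB'$. Fix such a $Y$, and put $R=K^0(Y)\otimes\Z_p$.

\subsection{Adams operations}
For each $j$, evaluation gives a fibrewise map $S^3\to S^{1+jt}$ over $Y$. Its suspension pulls $\beta_2U_j$ back to $\beta L_j$, for some $L_j\in K^0(Y)$. By Lemma~\ref{lem:split}(3) we have $L=\sum_jL_j$. With a suitable sign convention $L_1$ has rank one.

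For any class $y$ one has $\lambda^q(\beta_2y)=(-1)^{q-1}\beta_2\psi^qy$. Apply $\lambda^q$ to $\beta_2U_j$ and to its pullback $\beta_2(\beta_2L_j)$. Naturality gives
\begin{equation}\label{eq:psi}
q\,\psi^qL_j=[q]^jL_j\qquad\text{for all }q\geq1.
\end{equation}

We say that $y\in R$ has \emph{weight $m$} if $\psi^qy=q^my$ for all $q\geq1$. Recall that $\psi^p(y)=y^p+p\,\delta(y)$ for an operation $\delta$ that commutes with all $\psi^q$. Let $R_f\subset R$ be the kernel of restriction to the $(2f-1)$-skeleton. This filtration is finite and multiplicative. For $f\geq1$, the operations $\psi^q$ and $\delta$ act on $R_f/R_{f+1}$ by $q^f$ and $p^{f-1}$.

\subsection{Divided powers}
Rationally, \eqref{eq:psi} says that $L_1=(e^u-1)/u$. The next lemma gives an integral form of this. Let $D\subset\Q_p[[X]]$ be the ring of series $\sum c_mX^m$ such that
\[
v_p(c_m)\geq-v_p\bigl((ps)!\bigr),\qquad s=\lfloor m/(p-1)\rfloor.
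\]
It contains $e^X$ and $(e^X-1)/X$, because $m+1\leq ps+p-1$. Let $\psi^q$ act on $D$ by $X\mapsto qX$. The passage from $\delta$ to divided powers in the proof is standard in the theory of $\delta$-rings; compare \cite[\S2.5]{BS}. We give the details because $R$ may have torsion.

\begin{lem}\label{lem:D}
There is a $\Z_p$-algebra map $D\to R$ that commutes with all $\psi^q$, sends $e^X$ to $t$, and sends $(e^X-1)/X$ to $L_1$.
\end{lem}

\begin{proof}
Put $z=\psi^p(L_1)/L_1$, so that $pz=[p]$. Write $[p]=(t-1)^{p-1}+pP(t)$, where $P$ is an integer polynomial with $P(1)=1$. Define
\[
y=(t-1)/L_1,\qquad y_0=(z-P(t))/L_1^{p-1}.
\]
Then $py_0=y^{p-1}$, and $y$ has weight one by \eqref{eq:psi}.

We claim that $y_0$ has weight $p-1$. Let $A$ be the localisation of $\Z[t]$ at $(p,t-1)$, and let $A'=A[z]/(pz-[p])$. This ring has no $p$-torsion, so it is the subring of $\Q(t)$ generated by $A$ and $[p]/p$. It maps to $R$. In $R$ we have
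\[
\psi^qz=z\,\psi^p([q])/[q]\quad(p\nmid q),\qquad \psi^pz=\delta([p])+p^{p-1}z^p.
\]
The first identity follows from \eqref{eq:psi}, and the second from applying $\delta$ to $pz=[p]$. Both also hold in $\Q(t)$, so $A'\to R$ commutes with the Adams operations. In $A'$ the element $z-P(t)$ equals $(t-1)^{p-1}/p$, so $\psi^q$ multiplies it by $[q]^{p-1}$. The claim follows on dividing by $L_1^{p-1}$, using $[p]=pz$ in the case $q=p$.

Next, put $m_i=(p-1)p^i$, and define inductively
\[
y_{i+1}=p^{m_i-1}y_i-\delta(y_i).
\]
Suppose that $y_i$ has weight $m_i$. Then $py_{i+1}=y_i^p$. For an integer $a$ it follows that
\[
\delta(ay_i)=a\,\delta(y_i)+(a-a^p)\,y_{i+1}.
\]
Taking $a=q^{m_i}$ gives $\psi^qy_{i+1}=a^py_{i+1}$. So $y_{i+1}$ has weight $m_{i+1}$, and the induction continues.

We show that $y_i=0$ for large $i$. If $y_i\in R_f$ with $f\geq1$, then
\[
y_{i+1}\equiv(p^{m_i-1}-p^{f-1})\,y_i\pmod{R_{f+1}}.
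\]
We have $y_0\in R_1$, so for $p=2$ this gives $y_1\in R_2$. For odd $p$ already $y_0\in R_2$, since the unit $2^{p-1}-2$ kills its class in $R_1/R_2$. For $i\geq1$ and $f\geq2$ the coefficient above is divisible by $p$. Moreover, $y_i$ is torsion for large $i$, because a multiple of it equals $y_0^{p^i}=0$. So the $y_i$ eventually lie in each $R_f$, and hence vanish.

Consider now the elements $Y_i=X^{m_i}/p^{1+p+\dots+p^i}$ of $D$. They satisfy $pY_0=X^{p-1}$ and $pY_{i+1}=Y_i^p$. These relations reduce every monomial in $X$ and the $Y_i$ to a multiple of some $X^a\prod Y_i^{a_i}$ with $a<p-1$ and $a_i<p$. By Legendre's formula, the latter monomials form a basis of the polynomials in $D$. So $X\mapsto y$ and $Y_i\mapsto y_i$ define an algebra map on these polynomials, which commutes with the $\psi^q$. It vanishes in large degrees, and therefore extends to $D$.

Let $L_1'$ be the image of $(e^X-1)/X$. Then the image of $e^X$ is $1+L_1'y$, so it remains to show that $L_1'=L_1$. Both elements lie in $1+R_1$ and solve the equation
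\[
\psi^p(w)=w\cdot\bigl(P(1+wy)+y_0w^{p-1}\bigr).
\]
Their difference $\varepsilon\in R_1$ thus satisfies $\psi^p\varepsilon\in\varepsilon(1+R_1)$. If $\varepsilon\in R_f$, this gives $(p^f-1)\varepsilon\in R_{f+1}$, so $\varepsilon\in R_{f+1}$. Hence $\varepsilon=0$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:J}}
Let $q$ be a primitive root modulo $p^2$, with $q=3$ if $p=2$. By the Adams conjecture~\cite{Qui}, it suffices to show that $L\bar V-p\in(\psi^q-1)R$.

Put $x_j=L_j/L_1^j$. Then $\psi^qx_j=q^{j-1}x_j$ by \eqref{eq:psi}. Using Lemma~\ref{lem:D} to regard $R$ as a $D$-algebra, we have
\[
L\bar V=\sum_{j=1}^{p-1}F_jx_j,\qquad F_j=\Bigl(\frac{e^X-1}X\Bigr)^j\,\sum_{a=0}^{p-1}e^{-aX}\in D.
\]
Since $(t-1)^j\bar V=(t-1)^{j-1}(t-t^{1-p})$, the coefficient of $X^m$ in $F_j$ is
\[
c_m=\frac{M_{m+j}}{(m+j)!},\qquad M_l=\sum_{a=1}^j(-1)^{j-a}\binom{j-1}{a-1}\bigl(a^l-(a-p)^l\bigr).
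\]
The operation $\psi^q$ multiplies $X^mx_j$ by $q^w$, where $w=m+j-1$. The only term with $w=0$ is the constant $p$. So it suffices to show that $\sum_{w>0}c_mX^m/(q^w-1)$ lies in $D$ for each $j$. That is, we need
\begin{equation}\label{eq:val}
v_p(c_m)+v_p\bigl((p\lfloor m/(p-1)\rfloor)!\bigr)\geq v_p(q^w-1)\qquad\text{for }w>0.
\end{equation}

Let $p=2$, so that $j=1$ and $w=m$. For odd $m$ we have $c_m=0$. For even $m$ we have $c_m=2/(m+1)!$, and \eqref{eq:val} reads $m+1\geq2+v_2(m)$, which is true.

Let $p$ be odd. If $p-1$ does not divide $w$, the right hand side of \eqref{eq:val} is zero, and the inequality holds because $F_j\in D$. Otherwise write $w=(p-1)s$. The right hand side is then $1+v_p(s)$, and there are three cases.
\begin{itemize}
\item $j=1$. Here $m=(p-1)s$ and $M_{m+1}=1-(1-p)^{m+1}$, so $v_p(c_m)=1-v_p(m!)$. The left hand side is $1+v_p((ps)!/m!)\geq1+v_p(ps)$.
\item $j\geq2$ and $s=1$. Here $m+j=p$. Since $a^p\equiv(a-p)^p\pmod{p^2}$, we get $v_p(c_m)\geq1$.
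\item $j\geq2$ and $s\geq2$. The numbers $a$ and $a-p$ are prime to $p$, so $M_{w+1}\equiv M_1=0$ modulo $p^{1+v_p(s)}$. Moreover $\lfloor m/(p-1)\rfloor=s-1$, and
\[
v_p\bigl((p(s-1))!\bigr)=v_p\bigl((ps-1)!\bigr)\geq v_p\bigl((w+1)!\bigr).
\]
\end{itemize}
In each case \eqref{eq:val} follows.\qed

\section{Bubble families}\label{sec:bubbles}

We now describe the framed family that underlies concentrated instantons, and evaluate $\nu$ on it.

Fix $r_0>0$ smaller than the injectivity radii of the fibres. We take it so small that the ball $N_x\subset E_b$ of radius $r_0$ about $x$ misses $D_\infty$ for $x\in\Delta$, and lies in the trivialised round region for $x\in E'$.

For $x\in E_b$, let $\bS_x$ be the $SU(2)$-bundle over $E_b$ obtained by gluing the trivial bundle $S^+_x$ on $N_x$ to the trivial bundle $S^-_x$ on its complement. The gluing map is Clifford multiplication by the unit vectors of $T^v_xE$. We name the two spinor bundles so that $\bS_x$ has charge one.

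\begin{defn}
Let $\wt Z$ be the space of pairs $(x,[j])$, where $x\in E$ and $j\colon\bS_x(\infty)\to V$ is an isometric embedding, taken up to a unit scalar. The \emph{bubble family} over $\wt Z$ is
\[
(\bS_x\otimes\C j)\oplus(\operatorname{im}j)^\perp,
\]
with its evident framing. Let $\wt Z_0\subset\wt Z$ be the subspace where $\operatorname{im}j=1\oplus t$. We write $Z$ and $Z_0$ for the Borel constructions, and $\pi$ for their projections to $E$.
\end{defn}

The fibre of $\wt Z\to E$ is the connected manifold $\Lambda$ of isometric embeddings $\C^2\to V$ up to scalars. It has dimension $4p-5$. Sending $j$ to $j(e_1)\otimes j(e_2)^*$ identifies it with the unit cotangent bundle of $\PP(V)$. An element of $\T$ that fixes a point of $\Lambda$ has a repeated eigenvalue on $V$, so it has order less than $p$.

The action on $\wt Z_0$ is free, and $Z_0$ is equivalent to an $S^2$-bundle over $E$. For $p=2$ we have $Z=Z_0$.

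\begin{lem}\label{lem:bubble}
The classifying map $Z\to\cB$ of the bubble family has the following properties.
\begin{enumerate}
\item Its restriction to $\pi^{-1}(E')$ factors up to homotopy through $\Lambda_{h\T}$.
\item The restriction of $\nu$ to $Z_0$ is homotopic to $\pm\eta(\Sigma)\circ\kappa\circ\pi$.
\end{enumerate}
\end{lem}

\begin{proof}
On the round sphere, trivialise the spinor bundle $S^+$ radially from $x$ and from $-x$. The two trivialisations differ by Clifford multiplication. So $\bS_x\cong S^+$, continuously in $x$. For $x\in E'$ the bundle $\bS_x$ is the pullback under $h$ of its round analogue. Hence over $E'$ the space $\wt Z$ is $E'\times\Lambda$, and the clutching function depends only on the point of $\Lambda$. This proves (1).

The clutching function of $\bS_x$ along the equator is a homotopy equivalence from $S^3$ to $SU(\bS_x(\infty))$, the unit sphere of $\R\oplus\su(\bS_x(\infty))$. It defines a map $\bar\nu\colon E\to G/O$. On $Z_0$ the classifying map factors through $\cX$, and $j$ identifies this trivialisation with \eqref{eq:ev}. So $\nu|_{Z_0}=\bar\nu\circ\pi$.

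By the first paragraph, the analogue $\bar\nu_0$ of $\bar\nu$ for the round product bundle is nullhomotopic, and $\bar\nu$ agrees with $\bar\nu_0\circ h$ on $E'$. We compute their difference on $\Delta$.

For $x\in\Delta$ over $b$, write $D_{0,b}$ for the half of $E_b$ that contains $x$. Choose a retraction $\varrho_x$ of $D_{0,b}\setminus\operatorname{int}N_x$ onto $\partial N_x=S(T^v_xE)$; this is a contractible choice. The clutching function of $\bS_x$ is then $y\mapsto\varrho_x(y)\varrho_x(*)^{-1}$. The map $v\mapsto v\varrho_x(*)^{-1}$ is a linear isometry $T_x^vE\to\R\oplus\su(S^-_x)$. So on $\Delta$ the map $\bar\nu$ classifies $T^vE$, with the fibre homotopy trivialisation
\[
S^3=\partial D_{0,b}\hookrightarrow D_{0,b}\setminus\{x\}\simeq S(T^v_xE).
\]
Since $h$ is the identity on $S^3$, this is the trivialisation induced by the homeomorphism $h$. Stably it is therefore the fibre homotopy trivialisation of $T\Delta$ induced by $h\colon\Delta\to B'\times D'$. Relative to the boundary, this is by definition the normal invariant of the smoothing $\Delta$, up to sign. So the difference class is $\pm\eta(\Sigma)$, which proves (2).
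\end{proof}

\section{Instanton families}\label{sec:instantons}

In Section~\ref{subsec:moduli} we set up the moduli space, and in Section~\ref{subsec:end} we compare its end with $\wt Z$. In Section~\ref{subsec:W} we replace it by a compact manifold.

\subsection{The moduli space}\label{subsec:moduli}
Let $\cM\to B$ be the space whose fibre over $b$ consists of the $SU(p)$-instantons of charge one on $E_b$, with a unitary identification of the fibre at $\infty$ with $V$. Two of these are identified if they differ by a unitary gauge transformation of constant determinant. The group $\T$ acts by changing the framing, and the universal bundle $\E$ is a framed family over $\cM$.

If $z\in\T$ fixes a framed connection, it commutes with its holonomy. If the eigenvalues of $z$ on $V$ were distinct, the bundle would be a sum of line bundles and have charge zero. So every stabiliser has order less than $p$, and is contained in the group of $d$-th roots of unity, where
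\[
d=(p-1)!.
\]

Put $m(A)=\max|F_A|$. By Uhlenbeck's compactness theorem~\cite{Uh1}, the invariant function $m$ is proper on $\cM$.

On the round sphere, every instanton of charge one is the sum of an $SU(2)$-instanton and a trivial connection, and the linearised equation is surjective; see \cite{AHS} and \cite[\S3.3]{DK}. The corresponding fibre of $\cM$ is equivariantly $\operatorname{int}D^5\times\Lambda$. On it $m$ is an increasing function of the radius in $D^5$, and the maximum of $|F_A|$ is attained at the radial projection to $S^4$.

Let $\cD_A=d_A^*\oplus d_A^+$ be the deformation operator, with coefficients in $\su(\E)$. For framed connections the index bundle is $\ind\cD+\su(V)$.

\begin{lem}\label{lem:index}
For a framed family of connections over a compact $\T$-space $Y$, we have $\ind\cD+\su(V)=\pm2r(L\bar V)$ in $KO_\T(Y)$.
\end{lem}

\begin{proof}
The index depends only on the class of $\su(\E)$ in $KO_\T(Y\times_BE)$, and additively so~\cite{AS}. Choose a small ball in $D_\infty\setminus\{\infty\}$. Its complement in each fibre is contractible, so there $\E$ can be trivialised as $V$. Thus $\su(\E)=\su(V)+w$, with $w$ supported in the ball. Since $\E=V+\beta L$, $\bar\beta=\beta$ and $\beta^2=0$, the complexification of $w$ is $\beta(L\bar V+\bar LV)$.

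The untwisted operator $d^*\oplus d^+$ has index bundle $-1$, because $H^1=H^+=0$ on each fibre. So the first summand contributes $-\su(V)$.

On the ball, the symbol of $d^*\oplus d^+$ is quaternion multiplication, which is the real symbol underlying the complex Bott generator. By excision, $w$ contributes $\pm r(L\bar V+\bar LV)=\pm2r(L\bar V)$.
\end{proof}

\subsection{The end}\label{subsec:end}

\begin{prop}\label{prop:end}
For $m_0$ large, the following hold on $\cM_0=\{m\geq m_0\}$.
\begin{enumerate}
\item The function $|F_A|$ has a unique maximum $x(A)$, depending continuously on $A$.
\item There is a $\T$-map $\rho\colon\cM_0\to\wt Z$ covering $x\colon\cM_0\to E$, such that $\E$ is isomorphic as a framed family to the pullback of the bubble family.
\end{enumerate}
\end{prop}

\begin{proof}
Let $x$ be a maximum of $|F_A|$, and put $\lambda=m(A)^{-1/2}$. For a Hermitian space $Q$ of dimension $p$, call a function $c$ from $S(T_x^vE)$ to the isometries $\E_x\to Q$ \emph{standard} if there are orthogonal decompositions
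\[
\E_x=(S_x^+\otimes\ell)\oplus Q',\qquad Q=(S_x^-\otimes\ell)\oplus Q',\qquad\dim\ell=1,
\]
in which $c$ is the sum of Clifford multiplication and the identity. These decompositions are determined by $c$. The standard functions form one orbit of $U(\E_x)\times U(Q)$, and so a compact manifold.

\emph{Step 1: concentration.} Take a sequence with $m\to\infty$, and rescale about $x$ by $\lambda^{-1}$. The rescaled curvatures are bounded, so a subsequence converges smoothly on compact sets, modulo gauge, to a non-flat instanton on $\R^4$. By the removal of singularities~\cite{Uh2} the limit extends over $S^4$. It must have charge one, and thus it carries all the energy. It is the basic instanton centred at $0$, of a fixed scale, plus a trivial connection. In radial gauge it has the form
\begin{equation}\label{eq:basic}
\frac{|y|^2}{|y|^2+\mathrm{const}}\;c^{-1}dc,\qquad c\text{ standard}.
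\end{equation}
The energy outside a large rescaled ball is small, so the $\varepsilon$-regularity estimate \cite[\S4.4]{DK} applies there. Hence, given $\varepsilon>0$, for every sufficiently large $R$ there is an $m_0$ such that on $\cM_0$:
\begin{enumerate}
\item[(a)] on the ball of radius $R\lambda$ about $x$, the rescaled connection in radial gauge is $\varepsilon$-close in $C^3$ to a connection \eqref{eq:basic};
\item[(b)] outside this ball, $\min(\operatorname{dist}(x,y),r_0)^2\,|F_A(y)|\leq\varepsilon$.
\end{enumerate}
The curvature norm of \eqref{eq:basic} has a unique and nondegenerate maximum. This proves (1).

\emph{Step 2: almost flat connections.} Let $N$ vary in a compact family of compact simply connected Riemannian manifolds, possibly with boundary. By \cite{Uh1}, a connection on $N$ with uniformly small curvature is, in some gauge, uniformly close to the product connection. Its Laplacian $\nabla^*\nabla$, with Neumann boundary conditions, then has exactly $p$ small eigenvalues. By elliptic estimates, the corresponding eigensections are uniformly close to constants in that gauge. Their span $Q(N)$ depends continuously on the connection and the metric. Evaluation trivialises the bundle as $N\times Q(N)$, almost isometrically if the volume is normalised.

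By (b), this applies to the exterior $E_b\setminus\operatorname{int}N_x$. It also applies to each geodesic sphere $S_r$ about $x$ with $R\lambda\leq r\leq r_0$, rescaled to unit size. The spaces $Q(S_r)$ form an equivariant vector bundle over the product of $\cM_0$ with an interval, so we may identify them with $Q:=Q(S_{R\lambda})$.

On $S_{r_0}$, the trivialisations coming from the sphere and from the exterior differ by an almost constant function. Deform it linearly to its average. We obtain a trivialisation by $Q$ outside the ball of radius $R\lambda$, which on $S_{R\lambda}$ is the one given by eigensections.

\emph{Step 3: the clutching function.} Inside that ball, trivialise the bundle radially by $\E_x$. By (a), the connection on $S_{R\lambda}$ is close to the flat connection $c^{-1}dc$ if $R$ is large. So the transition function $S(T^v_xE)\to\operatorname{Hom}(\E_x,Q)$ is uniformly close to a standard function. Project it to the nearest standard function in $L^2$. The linear homotopy to this projection stays invertible. Moving the gluing radius from $R\lambda$ to $r_0$, we get an isomorphism
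\[
\E\cong(\bS_x\otimes\ell)\oplus Q',
\]
where $\ell$ and $Q'$ are now bundles on $\cM_0$. All these constructions are continuous and equivariant, and we may take the isomorphism to be unitary. The framing at $\infty$ restricts to an embedding $\bS_x(\infty)\otimes\ell\to V$, and this defines $\rho$.
\end{proof}

\subsection{A compact nullbordism}\label{subsec:W}
The space $\cM$ need not be a manifold, and the action on it need not be free. We deal with the first problem by a virtual neighbourhood, as in \cite{Kon}. We deal with the second by extracting $d$-th roots, in the manner of the covering tricks of algebraic geometry. Let $\omega$ be a generator of $H^n(E;\Z)$.

\begin{prop}\label{prop:W}
There is a compact oriented manifold $\wt W$ with a free $\T$-action and a framed family, whose restriction to $\partial\wt W$ is the pullback of the bubble family along a $\T$-map $\rho\colon\partial\wt W\to\wt Z$. The quotient $W=\wt W/\T$ has dimension $n+4p-5$, and:
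\begin{enumerate}
\item the tangent bundle of $W$ is $J$-trivial;
\item the number $\frac1p\langle(\pi\rho)^*\omega\cup u^{2p-3},[\partial W]\rangle$ is a unit in $\Z_{(p)}$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Construction.} Let $C=\{m\leq m_0+2\}\subset\cM$, a compact set. Choose a ball $B''\subset B$ that contains $B'$ in its interior, and trivialise $E$ smoothly over it. There the instanton equation is an equivariant Fredholm section over the product of $B''$ with the Hilbert manifold of framed connections modulo gauge. Outside $B'$ the fibres are round, so the fibrewise linearisation is surjective.

By compactness, there are a finite-dimensional representation $O$ of $\T$ and an equivariant perturbation $\tau$, linear in $o\in O$ and supported over $\operatorname{int}B''$, such that the equation
\[
F_A^++\tau(b,A)\,o=0
\]
is fibrewise transverse along $C\times\{0\}$. Let $\cT$ be a small invariant neighbourhood of $C\times\{0\}$ in its solution set. It is a finite-dimensional $\T$-manifold with a framed family, and the zero set of $o\colon\cT\to O$ is open in $\cM$. Away from the support of $\tau$ it is open in $\cM\times O$. By Lemma~\ref{lem:index}, after shrinking $\cT$ we have
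\begin{equation}\label{eq:TT}
T\cT-O=TB\pm2r(L\bar V).
\end{equation}
In particular this virtual bundle is orientable, and we fix an orientation of it.

All stabilisers act trivially on $t^d$. So there are finitely many smooth equivariant functions $\sigma_1,\dots,\sigma_N\colon\cT\to t^d$ without a common zero on $C$. After shrinking again, they have none on $\cT$. The group $\T$ acts freely on $\cT'=\cT\times(t^{\oplus N}\setminus0)$. On $\cT'/\T$ consider the section
\[
s=(o,\;z_1^d-\sigma_1,\;\dots,\;z_N^d-\sigma_N)
\]
of the bundle $O\oplus(t^d)^{\oplus N}$.

Fix $b_0\in B\setminus B''$. Let $\mu$ be a smooth invariant function on $\cT$ with $|\mu-m|<\frac12$, equal to $m$ near the part of $\cM_0\cap C$ that lies over $b_0$. Choose a regular value $c$ of $\mu$ close to $m_0+1$. The zero set of $s$ in $\{\mu\leq c\}$ is compact. Perturb $s$ slightly and generically, and let $W$ be the nearby part of the perturbed zero set in $\{\mu\leq c\}$. This is a compact oriented manifold, of dimension $(k+1)+4p-1=n+4p-5$. Let $\wt W$ be its preimage in $\cT'$.

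The map $\rho$ and the isomorphism of Proposition~\ref{prop:end} extend equivariantly from the compact set $C\cap\cM_0$ to a neighbourhood of it in $\cT$. If the perturbation is small, $\partial\wt W$ lies over this neighbourhood.

\emph{Proof of (1).} By \eqref{eq:TT}, and since $B$ is a sphere, $TW$ is stably
\[
\pm2r(L\bar V)+N\cdot r(t-t^d).
\]
The first term is $J$-trivial by Proposition~\ref{prop:J}. So is the second, since $z\mapsto z^d$ has degree prime to $p$.

\emph{Proof of (2).} The class $\omega$ is dual to a point $x_0\in E_{b_0}$. In the round moduli space, the equations $x(A)=x_0$ and $m(A)=c$ cut out a copy of $\Lambda$ transversely. So up to sign the pairing in (2) equals $\int_{\Lambda'/\T}u^{2p-3}$. Here $\Lambda'\subset\Lambda\times(t^{\oplus N}\setminus0)$ is the zero set of a generic invariant perturbation of the equations $z_i^d=\sigma_i$.

The projection $\Lambda'\to\Lambda$ is equivariant and has degree $d^N$. Computing with a connection form pulled back from $\Lambda$, we find that the integral is $d^N$ times the orbifold integral $\int_{\Lambda/\T}u^{2p-3}$.

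Now $\Lambda$ bounds the unit disc bundle of $T^*\PP(V)$. Its fixed points are the $p$ coordinate lines, and at the $a$-th of these the weights are $\pm(a'-a)$ for $a'\neq a$. The localisation formula for manifolds with boundary~\cite{Kal} gives
\[
\int_{\Lambda/\T}u^{2p-3}=\pm\sum_{a=0}^{p-1}\frac1{\bigl(a!\,(p-1-a)!\bigr)^2}=\pm\frac1{d^2}\binom{2p-2}{p-1}.
\]
The binomial coefficient is divisible by $p$ exactly once, and $d$ is prime to $p$.
\end{proof}

\section{Vanishing of the normal invariant}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:main}}
The kernel of $\eta\colon\Theta_n\to\pi_n(G/O)$ is $bP_{n+1}$~\cite{KM,MM}. So we have to show that $\eta(\Sigma)$ vanishes in $\pi_n(G/O)_{(p)}$, for our arbitrary prime $p$.

Define the \emph{degree} of a class in $\pi_n^s(Z)$ to be its image in $H_n(E;\Z_{(p)})\cong\Z_{(p)}$. By Proposition~\ref{prop:W}(1), the Pontryagin--Thom collapse gives a class $[W]\in\pi^s_{n+4p-5}(W,\partial W)$ that lifts the fundamental class. Pull the class $g$ of Proposition~\ref{prop:g} back to $W$, and put
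\[
\zeta=\rho_*\,\partial\bigl(g\cap[W]\bigr)\in\pi_n^s(Z).
\]
The degree of $\zeta$ is a unit, by Proposition~\ref{prop:W}(2). The composite $\partial W\to Z\to\cB$ extends over $W$, so
\begin{equation}\label{eq:dies}
\zeta\text{ maps to zero in }\pi_n^s(\cB).
\end{equation}

Since $G/O$ is an infinite loop space, any map $f\colon Z\to(G/O)_{(p)}$ induces a homomorphism $f_*\colon\pi_n^s(Z)\to\pi_n(G/O)_{(p)}$. If $f$ factors through $\cB$, then $f_*\zeta=0$ by \eqref{eq:dies}.

Let $p=2$, and take $f=\nu|_Z$. Since $Z=Z_0$, Lemma~\ref{lem:bubble}(2) gives
\[
0=f_*\zeta=\pm\deg(\zeta)\,\eta(\Sigma),
\]
and we are done.

Let $p$ be odd. We use Sullivan's splitting of spaces
\[
(G/O)_{(p)}\simeq BSO_{(p)}\times\cok;
\]
see \cite[Ch.~5]{MM}. The homotopy groups of the first factor are torsion free. Those of the second vanish below degree $2p(p-1)-2$~\cite{Toda}. Let $\epsilon$ be the self-map of $(G/O)_{(p)}$ that projects onto $\cok$. It fixes the torsion class $\eta(\Sigma)$. Take $f=\epsilon\circ\nu|_Z$.

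The stabilisers on $\Lambda$ have order prime to $p$, so $\Lambda_{h\T}$ has no $p$-local cohomology above degree $4p-6$. As $4p-6<2p(p-1)-2$, every map $\Lambda_{h\T}\to\cok$ is nullhomotopic. By Lemma~\ref{lem:bubble}(1), $f$ is therefore nullhomotopic on $Z'=\pi^{-1}(E')$. Consider the exact sequence
\[
\pi_n^s(Z')\longrightarrow\pi_n^s(Z)\longrightarrow\pi_n^s(Z,Z')\cong\pi_0^s(\Lambda_{h\T})=\Z_{(p)}.
\]
Its second map is the degree. So $f_*$ vanishes on classes of degree zero.

Let $\zeta_0\in\pi_n^s(Z_0)$ be one half of the Becker--Gottlieb transfer~\cite{BeG} of $\pi_*\zeta$ along the $S^2$-bundle $Z_0\to E$. It has the same degree as $\zeta$. Using Lemma~\ref{lem:bubble}(2), we conclude that
\[
0=f_*\zeta=f_*\zeta_0=\pm\deg(\zeta)\,\eta(\Sigma).
\]
Since $\deg(\zeta)$ is a unit, this completes the proof.\qed

\begin{rem}
The rank $p$ is used in two opposite directions. It must be at most $p$ for Lemma~\ref{lem:split}, and for the stabilisers to have order prime to $p$. On the other hand, forgetting the action of $\T$, the index bundle is $2\dim V$ times $r(L)$. The factor $\dim V=p$ is what makes Proposition~\ref{prop:J} possible.
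\end{rem}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:even}]
For odd $k$ we have $bP_{k+6}=0$. So $\Gamma$ vanishes, which by \eqref{eq:gromoll} is the first claim. Next,
\[
\pi_k\mathrm{Diff}^+(S^4)\cong\pi_kSO(5)\oplus\pi_k\Diffp(D^4).
\]
Adding $\varphi\in\pi_k\Diffp(D^4)$ to the clutching function of a bundle changes its total space by connected sum with $\pm\Gamma(\varphi)$. This gives the second claim. For $4\mid k$ the group $bP_{k+6}$ is generated by the Kervaire sphere, which has order at most two.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:PL}]
The map factors through $\pi_n(PL/O)$, which vanishes for $n\leq6$. For $n\geq7$ we use the piecewise linear form of Morlet's theorem \cite[Thm.~4.4]{BL}, which holds in all dimensions. It identifies $\pi_n(PL_4/O_4)$ with $\pi_{n-5}\Diffp(D^4)$, and stabilisation with the Gromoll map; see also \cite[\S1.3]{CSS}. So the first claim is Theorem~\ref{thm:main}.

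For a bundle $S^{n+1}\to BPL_4$, the obstruction to lifting its stable spherical fibration to $BO$ is its image under
\[
\pi_{n+1}BPL_4\longrightarrow\pi_n(PL_4/O_4)\longrightarrow\pi_n(G/O),
\]
and this is zero.
\end{proof}

\end{document}
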